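\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Lyapunov exponent of a branching recursion]{On the Lyapunov exponent of a multidimensional branching affine recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_1,\ldots,A_N$ be invertible random matrices and let $B$ be a random vector. Iteration of the equation
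\[
R\stackrel{\mathcal D}{=}\sum_{i=1}^N A_iR_i+B
\]
produces sums of matrix products over the generations of a Galton--Watson tree. Assuming only supercriticality and finite second moments, we show that these sums have an almost sure exponential growth rate, and we compute it. No positivity, irreducibility, proximality or independence between the coefficients is required. The result is a Furstenberg--Kesten theorem for branching recursions. It leads to an existence criterion for $R$ and to the tail exponent of $R$. For complex scalars it gives the three-phase formula for directed polymers on trees in the whole phase diagram, with arbitrary dependence between moduli and phases. Under a small ball condition we also prove the prediction of Cook and Derrida that the same formula describes the top Lyapunov exponent of products of large sparse random matrices.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

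We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the standard scalar product and norm of $\R^d$. The operator norm of a matrix $a$ is $\|a\|$, its transpose is $a^*$ and its spectral radius is $r(a)$. If $X$ is a random vector, then $X'$ is an independent copy of $X$, and $\|X\|_s=(\E|X|^s)^{1/s}$ for $s>0$. The constants $c,C>0$ may change from line to line.

Let $(B,A_1,\ldots,A_N)$ consist of a random vector $B\in\R^d$ and a random number $N\ge0$ of invertible real $d\times d$ matrices. Their joint law is arbitrary, subject to the standing assumption
\begin{equation}\label{H}
\E N>1,\qquad \E\Big(N+|B|+\sum_{i=1}^N\|A_i\|\Big)^2<\infty .
\end{equation}
We consider the equation
\begin{equation}\label{eq}
R\stackrel{\mathcal D}{=}\sum_{i=1}^N A_iR_i+B,
\end{equation}
where the $R_i$ are independent copies of $R$, independent of the coefficients.

Attach an independent copy $(B(v),A_1(v),\ldots,A_{N(v)}(v))$ of the coefficients to every finite word $v$ of positive integers. The children of $v$ are $v1,\ldots,vN(v)$, and the descendants of the empty word form a supercritical Galton--Watson tree. Sums over $|v|=n$ run over its $n$--th generation. Put $L(\emptyset)=I$ and $L(vi)=L(v)A_i(v)$. Iterating \eqref{eq}, one meets
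\[
W_n=\sum_{|v|=n}L(v)B(v)\qquad\text{and}\qquad Z_n=\sum_{|v|=n}L(v).
\]
For $N=1$ the matrix $Z_n$ is a product of independent matrices. It has a Lyapunov exponent by the theorem of Furstenberg and Kesten \cite{FK}, and the sign of this exponent governs the solvability of \eqref{eq}, see Bougerol and Picard \cite{BP}. Our purpose is to find the corresponding exponent in the presence of branching. Here $Z_n$ is no longer a product, so the subadditive ergodic theorem does not apply, and its exponentially many terms may cancel.

Mirek \cite{Mi}, extending the one dimensional work of Jelenkovi\'c and Olvera--Cravioto \cite{JO}, solved \eqref{eq} and studied the tail of $R$ for independent nonnegative matrices generating a contractive and strongly irreducible semigroup. Further classes of matrices, and the homogeneous equation, are treated in \cite{BDMM,BDGM,Me,MeM}. These papers start from an exponent $s$ for which $\E\sum_{|v|=n}\|L(v)\|^s$ does not grow exponentially. We shall see that in general a solution may exist although there is no such $s$. The growth of the largest single product was found by Grama, Mentemeier and Xiao \cite{GMX} under density and irreducibility assumptions.

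For scalars, $Z_n$ is the partition function of a directed polymer on a tree. Positive weights are covered by \cite{DS,BPP}. For complex weights Cook and Derrida \cite{CD} predicted three phases, and used the polymer to predict the Lyapunov exponent of large sparse matrices. Derrida, Evans and Speer \cite{DES} proved the formula on the tree for i.i.d.\ weights whose modulus and phase are independent. Medina-Espinosa and Moreno Flores \cite{MM} removed the independence of modulus and phase from most of the phase diagram, and obtained almost sure convergence. See also \cite{BJM} for complex cascades.

\medskip
We now collect the definitions needed for the statements. Let
\[
\mu=\E\sum_{i=1}^N\delta_{A_i},\qquad M=\E Z_1,\qquad D=Z_1-M,\qquad b=\E B .
\]
A subspace of $\R^d$ is \textbf{invariant} if it is preserved by every element of $\supp\mu$. A \textbf{subquotient} is a space $E=U/U'$, where $U'\subsetneq U$ are invariant. It is \textbf{irreducible} if no invariant subspace lies strictly between $U'$ and $U$. We give $E$ the quotient norm and write $\|a\|_E$ for the norm of the operator induced by $a$. The \textbf{pressure} of $E$ is
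\[
\La_E(s)=\lim_{n\to\infty}\frac1n\log m_{n,E}(s),\qquad m_{n,E}(s)=\E\sum_{|v|=n}\|L(v)\|_E^s,\qquad s\ge0 .
\]
We abbreviate $\La=\La_{\R^d}$. In the notation of \cite{Mi}, $\La(s)=\log(N\kappa(s))$.

A \textbf{composition series} of an invariant subspace $F$ is a chain $0=F_0\subset\ldots\subset F_k=F$ of invariant subspaces with irreducible quotients $E_l=F_l/F_{l-1}$. These quotients are the \textbf{factors} of $F$. By the Jordan--H\"older theorem they do not depend on the series, up to order and isomorphism. We define $\ga(0)=-\infty$ and
\begin{equation}\label{gamma}
\ga(F)=\inf\ \max_{1\le l\le k}\frac{\La_{E_l}(s_l)}{s_l},
\end{equation}
where the infimum is over all composition series of $F$ and all exponents
\[
0<s_1\le s_2\le\ldots\le s_k\le2 .
\]
For $x>\ga(F)$ let $H_x(F)$ be the smallest invariant subspace $H\subseteq F$ such that every factor $E$ of $F/H$ satisfies $\La_E(s)<sx$ for some $s\in(1,2]$. It exists because $F/(H\cap H')$ embeds in $F/H\oplus F/H'$. It is monotone in $x$, hence constant for $x$ close to $\ga(F)$. We denote this constant value by $H(F)$, with $H(0)=0$. Informally, $H(F)$ collects the directions in which the expectation of $W_n$ may be carried by rare events.

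We begin with the equation itself.

\begin{thm}\label{thm1}
Let $\ga=\ga(\R^d)$. Assume that no nonempty proper affine subspace $V\subset\R^d$ satisfies $B+\sum_{i=1}^NA_iV\subseteq V$ a.s.
\begin{enumerate}
\item[(i)] If $\ga>0$, then \eqref{eq} has no solution.
\item[(ii)] If $\ga<0$ and $b\in(I-M)\R^d+H_0(\R^d)$, then \eqref{eq} has a solution $R$, given by \eqref{defR} below. The condition on $b$ holds whenever $1$ is not an eigenvalue of $M$.
\item[(iii)] In case {\rm(ii)} let $\chi=\min_E\sup\{s>0:\La_E(s)<0\}$, the minimum being over the factors of $\R^d$. If $\E(|B|+\sum_i\|A_i\|)^p<\infty$ for some finite $p>\chi$, then
\[
\lim_{t\to\infty}\frac{\log\P(|R|>t)}{\log t}=-\chi .
\]
\end{enumerate}
\end{thm}

The case $\ga=0$ is not decided here. Part (iii) is a statement on the logarithmic scale, and we do not look for tail constants as in \cite{Mi}. Our main result is the following.

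\begin{thm}\label{thm2}
Let $F$ be the smallest invariant subspace which almost surely contains $B-b$ and all the vectors $DM^nb$, $n\ge0$. Put
\[
\rho=\lim_{n\to\infty}\frac1n\log\dist\big(M^nb,H(F)\big)\in[-\infty,\infty).
\]
Then, almost surely on the event that the tree is infinite,
\[
\lim_{n\to\infty}\frac1n\log|W_n|=\max\{\ga(F),\rho\}.
\]
\end{thm}

The limit $\rho$ exists by the Jordan form of $M$ on $\R^d/H(F)$. The only hypothesis of Theorem \ref{thm2} is \eqref{H}. To state the irreducible case, let
\begin{equation}\label{lastar}
\la_*=\inf_{0<s\le2}\Psi(s),\qquad
\Psi(s)=\begin{cases}\La(s)/s,&0<s\le1,\\ \max\{\La(s)/s,\ \log r(M)\},&1<s\le2.\end{cases}
\end{equation}

\begin{cor}\label{cor}
Almost surely on survival, $\frac1n\log\|Z_n\|$ converges to a constant. If $\R^d$ is irreducible and $Z_1$ is not a.s.\ constant, the limit is $\la_*$.
\end{cor}

The three phases of \cite{CD} correspond to $\la_*=\log r(M)$, to $\la_*=\La(2)/2$, and to $\la_*=\La(s)/s$ at a minimum point $s<2$ of $\La(s)/s$. Nonzero complex weights act irreducibly on $\mathbb C=\R^2$, unless they are all real, in which case we take $d=1$. So Corollary \ref{cor} applies to them with $\La(s)=\log\E\sum_i|A_i|^s$ and $r(M)=|\E\sum_iA_i|$, whatever the dependence between moduli, phases and siblings.

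\medskip
We turn to the sparse matrices of \cite{CD}, allowing their entries to be $d\times d$ blocks. Let $N\ge2$ be fixed and let $A_1,\ldots,A_N$ be independent copies of $A$, as in \cite{Mi}. For $K\ge1$ consider the linear recursion on $(\R^d)^K$ given by
\begin{equation}\label{sparse}
X_i(t+1)=\sum_{j=1}^NA_j(i,t)X_{\sigma_j(i,t)}(t),\qquad 1\le i\le K,
\end{equation}
where the $A_j(i,t)$ are copies of $A$, the $\sigma_j(i,t)$ are uniform on $\{1,\ldots,K\}$, and all are independent. This is a product of i.i.d.\ $dK\times dK$ matrices. Let $\la_K$ be its top Lyapunov exponent.

\begin{thm}\label{thm3}
Suppose that $\E\|A\|^2<\infty$ and that, for some $C,\delta>0$,
\begin{equation}\label{ND}
\P(|\langle u,Az\rangle-y|\le\eps)\le C\eps^\delta\qquad\text{for all }|u|=|z|=1,\ y\in\R,\ \eps>0 .
\end{equation}
Then $\lim_{K\to\infty}\la_K=\la_*$.
\end{thm}

Condition \eqref{ND} implies irreducibility. It holds if $A$ has a bounded density on the space of real matrices, or is a complex number with a bounded density on $\mathbb C$. Some condition is needed: if $N=2$ and $A$ is a fair sign, the matrix in \eqref{sparse} vanishes with positive probability and $\la_K=-\infty$.

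Here is an example showing the role of the order in \eqref{gamma}. Fix $N\ge2$ and put $\ell=\log N$. Let $\zeta=\pm N^{-1/2}$ with a fair sign, and let $\log\eta$ be an independent Gaussian variable with mean $-4\ell$ and variance $8\ell$. For $N$ independent copies the pressures are $\ell(1-s/2)$ and $\ell(1-2s)^2$, so both scalar models have exponent $0$. Now take independent copies of
\[
A=\begin{pmatrix}\zeta&1\\0&\eta\end{pmatrix}.
\]
There is only one composition series, the infimum in \eqref{gamma} is attained at $s_1=s_2=7/8$, and $H(\R^2)=\R^2$. Hence $\|Z_n\|$ has exponent $9\ell/14$. For copies of $A^*$ the factors come in the opposite order, we may take $s_1=1/2$ and $s_2=2$, and the exponent is $0$. Thus the exponent is not determined by the diagonal blocks or by $\La$, and it changes under transposition. For copies of $N^{-1/2}A^*$, equation \eqref{eq} has a solution by Proposition \ref{constr} below, although $\La(s)>0$ for every $s\ge0$.

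\medskip
This acceleration is the matrix form of the anomalous spreading found by Weinberger, Lewis and Li \cite{WLL} and analysed by Biggins \cite{Bi} for reducible multitype branching random walks. The formula in Lemma \ref{flag}(a) is modelled on Biggins' formula for the speed. Our upper bounds use noninteger moments, as in \cite{DES}, with a different exponent on each factor. For the lower bounds we count large products by an embedded branching process, in the manner of \cite{Bi77}, and then exclude cancellation by the Kolmogorov--Rogozin inequality. This last step is what makes assumptions on signs or phases unnecessary.

\section{Pressure functions and invariant subspaces}

Let $\mu^{*n}$ be the $n$--th multiplicative convolution power of $\mu$, so that $\E\sum_{|v|=n}f(L(v))=\int f\,d\mu^{*n}$. The linear span $\A$ of $\bigcup_{n\ge0}\supp\mu^{*n}$ is an algebra with unit. It contains $M$, and the invariant subspaces are exactly the $\A$--submodules of $\R^d$. Since $\E N>1$, we can fix $C_1\ge1$ such that
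\begin{equation}\label{G}
\mu(G)>1,\qquad\text{where }G=\{a:\|a^{-1}\|\le C_1\}.
\end{equation}
The sequence $m_{n,E}(s)$ is submultiplicative, so $\La_E=\inf_n\frac1n\log m_{n,E}$. The function $\La_E$ is convex, is upper semicontinuous on $[0,2]$, and depends only on the isomorphism class of $E$. Moreover $\La_E(s)\ge\log\mu(G)-s\log C_1$. In particular $\ga(F)$ is finite if $F\neq0$.

A subquotient $P$ of $F$ is called a \textbf{link} if it has exactly one minimal nonzero invariant subspace $S$ and exactly one maximal proper invariant subspace. The quotient of $P$ by the latter is denoted by $T$. Every irreducible $P$ is a link with $S=T=P$. We put
\[
\ga(S,T)=\inf_{0<s\le t\le2}\max\Big\{\frac{\La_S(s)}s,\frac{\La_T(t)}t\Big\}.
\]

\begin{lem}\label{flag}
Let $F\ne0$ be invariant.
\begin{enumerate}
\item[(a)] $\ga(F)$ is the maximum of $\ga(S,T)$ over the links of $F$.
\item[(b)] Let $x>\ga(F)$. There are a composition series of $F$, exponents $0<s_1\le\ldots\le s_k\le2$ and an index $l_0\ge0$ such that
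\begin{equation}\label{adm}
\La_{E_l}(s_l)<s_lx\ \text{ for all }l,\qquad s_l>1\iff l>l_0,
\end{equation}
and $F_{l_0}=H_x(F)$. We can take $s_1$ arbitrarily close to the minimum, over the factors $E$ of $F$, of $\sup\{s\in(0,2]:\La_E(s)<sx\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ga'$ be the maximum in (a). A composition series of $F$ induces on a link $U/U'$ the chain $((U\cap F_l)+U')/U'$, whose $l$--th quotient is zero or isomorphic to $E_l$. The first nonzero quotient is $S$ and the last is $T$. Hence $\ga'\le\ga(F)$. It remains to carry out the construction in (b) for every $x>\ga'$.

For each factor $E$, the set $I(E)=\{s\in(0,2]:\La_E(s)<sx\}$ is an interval, open in $(0,2]$. It is nonempty because $E$ is a link. Let $\alpha(E)<\beta(E)$ be its endpoints, and let $t_1<\ldots<t_q$ be the distinct values of $\beta$. Let $V_0=0$, and let $V_j$ be the smallest invariant subspace of $F$ such that all factors of $F/V_j$ have $\beta>t_j$. Then $0\ne V_1\subseteq\ldots\subseteq V_q=F$. We claim that
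\begin{equation}\label{claim}
\alpha(S)<t_j\le\beta(S)\qquad\text{for every factor $S$ of }V_j/V_{j-1}.
\end{equation}
The second inequality follows from the definition of $V_{j-1}$. For the first we pass to $F/V_{j-1}$, and so assume $V_{j-1}=0$.

Call an invariant subspace $U\subseteq F$ special if it has a unique maximal proper invariant subspace and the corresponding quotient has $\beta=t_j$. Let $V$ be the sum of all special subspaces. Suppose that $F/V$ has a factor $U_1/U_2$, $V\subseteq U_2$, with $\beta=t_j$. Take a minimal invariant $U\subseteq U_1$ not contained in $U_2$. All its proper invariant subspaces lie in $U\cap U_2$, and $U/(U\cap U_2)\simeq U_1/U_2$. So $U$ is special and $U\subseteq V\subseteq U_2$, which is absurd. Therefore $V_j\subseteq V$.

It follows that $S$ is isomorphic to a factor $U_1/U_2$ of some special $U$. Let $U'\subseteq U$ be maximal among the invariant subspaces with $U'\cap U_1=U_2$. Any larger invariant subspace of $U$ contains $U_1$. Thus $U/U'$ is a link whose minimal subspace is isomorphic to $S$ and whose quotient $T$ has $\beta(T)=t_j$. Since $\ga(S,T)<x$, there are $s\in I(S)$ and $t\in I(T)$ with $s\le t$. Then $\alpha(S)<s\le t\le t_j$, and \eqref{claim} follows.

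Refine $(V_j)$ to a composition series, and give all the factors of $V_j/V_{j-1}$ one exponent slightly smaller than $t_j$. These exponents increase with $j$, and they exceed $1$ exactly when $t_j>1$. Finally, $H_x(F)=V_j$ for the last $j$ with $t_j\le1$, and $H_x(F)=0$ if there is no such $j$.
\end{proof}

The next lemma joins growth on $S$ to growth on $T$. For irreducible $P$ it is a version of Feng's quasi-multiplicativity \cite{Fe}.

\begin{lem}\label{link}
Let $P$ be a link. There are $c>0$, integers $\ell_1,\ldots,\ell_m\ge0$ and open sets $O_1,\ldots,O_m\subset\A$ with $\mu^{*\ell_i}(O_i)>0$, such that for all $a,a'\in\A$ some $i$ satisfies
\begin{equation}\label{suit}
\|awa'\|_P\ge c\|a\|_S\|a'\|_T\qquad\text{for every }w\in O_i .
\end{equation}
\end{lem}

When \eqref{suit} holds we say that $i$ \emph{suits} $(a,a')$.

\begin{proof}
Let $J$ be the Jacobson radical of $\A$. It is a nilpotent two-sided ideal, and every module annihilated by $J$ is a direct sum of irreducible ones. Let $k\ge0$ be maximal with $J^kP\ne0$, where $J^0=\A$. Since $P$ is a link, $J^kP=S$ and $P/JP=T$. Every $w\in J^k$ therefore induces a linear map $\bar w:T\to S$, and not all of these maps vanish. The operator $awa'$ on $P$ factors through the map $a_S\bar wa'_T:T\to S$, where $a_S$ and $a'_T$ are the induced operators.

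Suppose $a_S\ne0$ and $a'_T\ne0$. Since $T$ is irreducible, $\A a'_TT=T$. Since $J^k$ is an ideal, the spaces $\bar wa'_TT$, $w\in J^k$, then span $S$. So $a_S\bar wa'_T\neq0$ for some $w\in J^k$. Homogeneity and compactness in $(a_S,a'_T)$ give
\[
\max\{\|awa'\|_P:w\in\A,\ \|w\|\le1\}\ge c\|a\|_S\|a'\|_T .
\]
Choose a basis $w_1,\ldots,w_m$ of $\A$ with $w_i\in\supp\mu^{*\ell_i}$. Choose neighbourhoods $O_i$ of $w_i$ so small that every selection $w_i'\in O_i$ is a basis in which the unit ball of $\A$ has uniformly bounded coordinates. If, with a small enough $c$, no $i$ suited $(a,a')$, we could select a violating $w_i'$ in each $O_i$. This would contradict the last display.
\end{proof}

\section{Construction of the solution}

Let $\F_n$ be generated by the coefficients attached to the words of length less than $n$. If $X$ is a function of all the coefficients, $[X]_v$ is the same function evaluated on the subtree rooted at $v$. For a vector $\xi$ which is a function of $(B,A_1,\ldots,A_N)$ we set
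\[
W_n(\xi)=\sum_{|v|=n}L(v)[\xi]_v .
\]
Then $\E W_n(\xi)=M^n\E\xi$ and $W_{n+k}(\xi)=\sum_{|v|=k}L(v)[W_n(\xi)]_v$.

We use two classical inequalities for independent vectors $Y_i\in\R^d$, see \cite[Chapter 2]{P}. First, $\E|\sum Y_i|^s\le C\sum\E|Y_i|^s$ for $s\le1$, and also for $1<s\le2$ if the $Y_i$ are centered (von Bahr--Esseen). Second, for centered $Y_i$ and $p>2$, Rosenthal's inequality says that $\E|\sum Y_i|^p\le C_p\big(\sum\E|Y_i|^p+(\sum\E|Y_i|^2)^{p/2}\big)$.

\begin{lem}\label{mom}
Let a composition series of $F$ and exponents $0<s_1\le\ldots\le s_k\le2$ satisfy \eqref{adm}. There is $C$ such that, for every $F$--valued $\xi$ with $\E\xi\in F_{l_0}$ and every $n$,
\[
\|W_n(\xi)\|_{s_1}\le Ce^{nx}\|\xi\|_2 .
\]
\end{lem}

\begin{proof}
Choose $x'<x$ for which \eqref{adm} still holds. Identify $E_l$ with $F_l\cap F_{l-1}^\perp$, so that the elements $a\in\A$ are block upper triangular on $F$, with blocks $a^{l,j}$. Let $Y_v$ be independent copies of a vector $Y\in E_l$, independent of $\F_n$, and centered if $s_l>1$. Conditioning on $\F_n$ gives
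\begin{equation}\label{basic}
\Big\|\sum_{|v|=n}L(v)^{l,l}Y_v\Big\|_{s_l}\le C\,m_{n,E_l}(s_l)^{1/s_l}\|Y\|_{s_l}\le Ce^{nx'}\|Y\|_{s_l}.
\end{equation}
Let $W^l_n$ be the $E_l$--component of $W_n(\xi)$. We show by downward induction on $l$ that
\begin{equation}\label{ind}
\|W_n^l\|_{s_l}\le C(n+1)^Ce^{nx'}\|\xi\|_2 .
\end{equation}
We have $W^l_{n+1}=\sum_iA_i^{l,l}[W^l_n]_i+Y_n$, where $Y_n=\sum_i\sum_{j>l}A_i^{l,j}[W_n^j]_i$. Hence
\begin{equation}\label{unroll}
W_n^l=\sum_{|v|=n}L(v)^{l,l}[W^l_0]_v+\sum_{m=0}^{n-1}\sum_{|v|=m}L(v)^{l,l}[Y_{n-1-m}]_v .
\end{equation}
Since $s_l\le s_j$ for $j>l$, the induction hypothesis and \eqref{H} bound $\|Y_n\|_{s_l}$ by the right side of \eqref{ind}. Here we use subadditivity if $s_l\le1$, and Minkowski's inequality given $\F_1$ otherwise. If $s_l>1$, then $W_0^l$ and $Y_n$ are centered, because $\E W_n(\xi)\in F_{l_0}$. So \eqref{basic} applies to every sum in \eqref{unroll}, and \eqref{ind} follows. The polynomial factor is absorbed on replacing $x'$ by $x$.
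\end{proof}

\begin{lem}\label{momp}
Let $p>2$ and $\E(\sum_i\|A_i\|)^p<\infty$. Suppose that $\La_E(2)<0$ and $\La_E(p)<0$ for all factors $E$ of $\R^d$. If $\E\xi=0$, then $\|W_n(\xi)\|_p\le Ce^{-cn}\|\xi\|_p$.
\end{lem}

\begin{proof}
The preceding induction works with all exponents equal to $p$, once the two ends of \eqref{basic} are compared with $s_l=p$ and some $x'<0$. Let $V_n$ be the sum in \eqref{basic} and let $E=E_l$. Then $\E|V_n|^2\le m_{n,E}(2)\E|Y|^2$. Rosenthal's inequality given $\F_m$ yields
\[
\E|V_{m+n}|^p\le C_p\,m_{m,E}(p)\,\E|V_n|^p+C_p\,\E\Big(\sum_{|u|=m}\|L(u)\|\Big)^p\,m_{n,E}(2)^{p/2}\,\E|Y|^p .
\]
By Minkowski's inequality, $\E(\sum_{|u|=m}\|L(u)\|)^p<\infty$ and $\|V_n\|_p\le C^n\|Y\|_p$. Fix $m$ with $C_p\,m_{m,E}(p)\le1/2$. Since $m_{n,E}(2)$ decays exponentially, iteration gives $\|V_n\|_p\le Ce^{-cn}\|Y\|_p$.
\end{proof}

\begin{prop}\label{constr}
Let $\ga(\R^d)<0$, and let $z\in\R^d$ satisfy $b-(I-M)z\in H_0(\R^d)$. Then the series
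\begin{equation}\label{defR}
R=z+\sum_{n=0}^\infty W_n(\xi),\qquad\xi=B+Z_1z-z,
\end{equation}
converges a.s.\ and solves \eqref{eq}. Under the moment assumption of Theorem \ref{thm1}{\rm(iii)}, $\E|R|^s<\infty$ for all $s<\chi$.
\end{prop}

\begin{proof}
Apply Lemma \ref{flag}(b) with $x=0$. The strict inequalities in \eqref{adm} persist for some $x<0$, and $\E\xi\in H_0(\R^d)$. By Lemma \ref{mom} the series converges a.s.\ and in $L^{s_1}$. Moreover
\[
R=z+\xi+\sum_iA_i([R]_i-z)=B+\sum_iA_i[R]_i .
\]
The exponent $s_1$ can be arbitrarily close to $\min\{\chi,2\}$, which settles the case $\chi\le2$. If $\chi>2$, convexity shows that every $\La_E$ is negative on $[2,\chi)$. Then $H_0(\R^d)=0$, and Lemma \ref{momp} applies with any exponent in $(2,\chi)$.
\end{proof}

\section{Application of the Kolmogorov--Rogozin inequality}

This section supplies the lower bounds. We first find about $e^{nh}$ vertices of generation $n$ whose products have norm about $e^{ny}$, with $y+h/2$ close to $\ga(F)$. We then show that they spread the sum over a region of size $e^{n(y+h/2)}$. We shall use the Paley--Zygmund inequality
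\begin{equation}\label{PZ}
\P\big(Y>\tfrac12\E Y\big)\ge\Big(\frac{\E Y}{2\|Y\|_s}\Big)^{s/(s-1)},\qquad Y\ge0,\ s>1 .
\end{equation}
A set of positive integers is \emph{syndetic} if it is infinite and has bounded gaps.

\subsection{Attainable pairs}
Let $E$ be an irreducible subquotient. A pair $(y,h)\in\R^2$ is \emph{attainable} for $E$, with block length $n\ge1$, if
\begin{equation}\label{att}
q(a):=\mu^{*n}\big(\{w:\|aw\|_E\ge e^{ny}\|a\|_E\}\big)\ge e^{nh}\qquad\text{for every }a\in\A .
\end{equation}
Concatenation of blocks shows that $n$ may be replaced by any of its multiples, and that rational convex combinations of attainable pairs are attainable. So the closure $\mathcal C_E$ of the set of attainable pairs is convex. By \eqref{G} it contains $(-\log C_1,\log\mu(G))$, a point with $h>0$. Put
\[
\phi_E(s)=\sup\{sy+h:(y,h)\in\mathcal C_E\}.
\]

\begin{lem}\label{dual}
We have $\phi_E\le\La_E$ on $[0,\infty)$. If $\int\|a\|^p\mu(da)<\infty$, then $\phi_E=\La_E$ on $(0,p)$.
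\end{lem}

\begin{proof}
Taking $a=I$ in \eqref{att} gives $m_{n,E}(s)\ge e^{n(sy+h)}$ for arbitrarily large $n$. Hence $\phi_E\le\La_E$, and $\phi_E$ is finite and convex on $[0,p]$.

Let $g_n(y)=\mu^{*n}(\{a':\|a'\|_E\ge e^y\})$. Apply Lemma \ref{link} to $P=E$ and put $\ell=\max_i\ell_i$. Given $a$, some index $i$ suits $(a,a')$ for a fraction at least $1/m$ of the mass defining $g_n(y)$. Consider the products $wa'a''$, where $w\in O_i$ and $a''$ is a product of $\ell-\ell_i$ elements of $G$. They show that
\[
\mu^{*(n+\ell)}\big(\{w:\|aw\|_E\ge ce^y\|a\|_E\}\big)\ge c\,g_n(y),
\]
with $c$ independent of $a$, $n$ and $y$. By the definition of $\phi_E$,
\[
g_n(y)\le C_se^{n\phi_E(s)-sy},\qquad 0\le s\le p .
\]
Let $0<s'<s<s''<p$. In $m_{n,E}(s)=\int_\R se^{sy}g_n(y)\,dy$ use this bound with $s'$ for $y<0$ and with $s''$ for $y>0$. We get $\La_E(s)\le\max\{\phi_E(s'),\phi_E(s'')\}$. Now let $s',s''\to s$.
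\end{proof}

\begin{lem}\label{weights}
Let $(y,h)$ be attainable for $E$ with block length $n$, and let $h\ne0$. For every $k$ there are $\F_{kn}$--measurable weights $\omega(v)\in[0,1]$, $|v|=kn$, which vanish unless $\|L(v)\|_E\ge e^{kny}$, and whose sum $\Omega_k$ satisfies
\[
\E\Omega_k=e^{knh},\qquad\E\Omega_k^2\le C\big(e^{2knh}+e^{knh}\big).
\]
\end{lem}

\begin{proof}
Put $\omega(\emptyset)=1$. If $|u|=jn$ and $v$ is a descendant of $u$ in generation $(j+1)n$, put
\[
\omega(v)=\omega(u)\,\frac{e^{nh}}{q(L(u))}\,\mathbf 1_{\{\|L(v)\|_E\ge e^{ny}\|L(u)\|_E\}} .
\]
Then $\omega\le1$, and $e^{-jnh}\Omega_j$ is a martingale. The subtrees rooted in generation $jn$ are independent and $\E N^2<\infty$. So the variance of $\Omega_{j+1}$ given $\F_{jn}$ is at most $C\sum_{|u|=jn}\omega(u)^2\le C\Omega_j$. Hence $e^{-2knh}\E\Omega_k^2\le1+C\sum_{j<k}e^{-jnh}$.
\end{proof}

\subsection{Counting large products}

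\begin{lem}\label{count}
Let $F\ne0$ be invariant and $x<\ga(F)$. There are $y\in\R$ and $h,c>0$, with $y+h/2>x$, such that for a syndetic set of $n$
\[
\P\big(\#\{v:|v|=n,\ \|L(v)\|_F\ge ce^{ny}\}\ge ce^{nh}\big)\ge c .
\]
\end{lem}

\begin{proof}
By Lemma \ref{flag}(a), $F$ has a link $P$ with $\ga(S,T)>x$. We shall build up a large population using $S$, and then continue using $T$.

\emph{Step 1: choice of the two stages.} Let $\mathcal K\subset\R^3$ be the convex hull of
\[
\{(h_1,h_1,y_1+h_1/2):(y_1,h_1)\in\mathcal C_S\}\cup\{(0,h_2,y_2+h_2/2):(y_2,h_2)\in\mathcal C_T\}.
\]
We claim that $\mathcal K$ meets the open set $(0,\infty)^2\times(x,\infty)$. Otherwise the separation theorem gives $p_1,p_2,p_3\ge0$, not all zero, such that $p_1z_1+p_2z_2+p_3z_3\le p_3x$ for $z\in\mathcal K$. Since $\mathcal C_S$ has a point with $h_1>0$, we have $p_3\neq0$, and we normalize $p_3=1$. Put
\[
s=(p_1+p_2+1/2)^{-1},\qquad t=(p_2+1/2)^{-1}.
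\]
Then $0<s\le t\le2$, $\phi_S(s)\le sx$ and $\phi_T(t)\le tx$. For $0<\eps<1$, Lemma \ref{dual} and convexity give
\[
\La_S((1-\eps)s)=\phi_S((1-\eps)s)\le(1-\eps)sx+\eps\log\E N,
\]
and similarly for $T$. Letting $\eps\to0$ we obtain $\ga(S,T)\le x$, a contradiction.

After a small perturbation we therefore have a rational $\theta\in(0,1)$ and attainable pairs $(y_1,h_1)$ for $S$ and $(y_2,h_2)$ for $T$ such that $h_1>0$, $h_2\ne0$, and
\[
(y,h)=\theta(y_1,h_1)+(1-\theta)(y_2,h_2)\quad\text{satisfies}\quad h>0,\ \ y+h/2>x .
\]
Choose their block lengths $n_1,n_2$ with $n_1/(n_1+n_2)=\theta$.

\emph{Step 2: joining the stages.} Fix $k$ and write $n=k(n_1+n_2)$ and $e_j=e^{kn_jh_j}$. Then $e_1\ge1$ and $e_1e_2=e^{nh}\ge1$. Let $\omega_1,\omega_2$ be the weights of Lemma \ref{weights} for the two pairs, with sums $\Omega^{(1)},\Omega^{(2)}$. For an index $i$ from Lemma \ref{link}, consider the vertices $uu'v$ with $|u|=kn_1$, $|u'|=\ell_i$ and $|v|=kn_2$, and put
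\[
Y_i=\sum_{uu'v}\omega_1(u)\,[\omega_2(v)]_{uu'}\,\mathbf 1_{\{[L(u')]_u\in O_i\}}\,\mathbf 1_{\{i\text{ suits }(L(u),[L(v)]_{uu'})\}} .
\]
Every term is at most $1$. For a nonzero term, \eqref{suit} gives
\[
\|L(uu'v)\|_F\ge\|L(uu'v)\|_P\ge ce^{ny}.
\]
Every pair of matrices is suited by some index, so the branching property gives $\sum_i\E Y_i/\mu^{*\ell_i}(O_i)\ge e_1e_2$. Hence $\E Y_i\ge ce_1e_2$ for some $i=i(k)$.

On the other hand $Y_i\le\sum_u\omega_1(u)[\Xi]_u$, where $\Xi=\sum_{|u'|=\ell_i}[\Omega^{(2)}]_{u'}$. We have $\E\Xi\le Ce_2$ and $\E\Xi^2\le C(e_2^2+e_2)$. Conditioning on $\F_{kn_1}$, we get
\[
\E Y_i^2\le\E(\Omega^{(1)})^2(\E\Xi)^2+\E\Omega^{(1)}\,\E\Xi^2\le C\big(e_1^2e_2^2+e_1e_2^2+e_1e_2\big)\le Ce_1^2e_2^2 .
\]
By \eqref{PZ}, $\P(Y_i\ge ce^{nh})\ge c$. This proves the lemma along the generations $k(n_1+n_2)+\ell_{i(k)}$.
\end{proof}

\subsection{The Kolmogorov--Rogozin inequality}
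The concentration function of a real random variable is $\Q(Y,r)=\sup_z\P(z\le Y\le z+r)$. We recall the following result, see \cite[Chapter 2]{P}.

\begin{thm}\label{KR}
There is an absolute constant $C$ such that, for independent real variables $Y_i$ and numbers $0<r_i\le r$,
\[
\Q\Big(\sum_iY_i,r\Big)\le Cr\Big(\sum_ir_i^2\big(1-\Q(Y_i,r_i)\big)\Big)^{-1/2}.
\]
\end{thm}

We need a vector form. Let $Y_i\in\R^d$ be finitely many independent vectors, and suppose that $\P(|Y_i-Y_i'|>r_0)\ge p$ for at least $k$ indices $i$. Then
\begin{equation}\label{KRv}
\sup_z\P\Big(\Big|\sum_iY_i-z\Big|\le r\Big)\le\frac{C\max\{r,r_0\}}{r_0\sqrt{kp}},\qquad r>0,
\end{equation}
with $C$ depending only on $d$. Indeed, for at least $k/d$ indices the same coordinate of $Y_i-Y_i'$ exceeds $r_0/\sqrt d$ in modulus with probability at least $p/d$. It remains to apply Theorem \ref{KR} to this coordinate, using $\P(|Y-Y'|>r)\le2(1-\Q(Y,r))$.

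\begin{prop}\label{spread}
Let $F\ne0$ be invariant and $x<\ga(F)$. Let $Y_0,\ldots,Y_{m_0}$ be $F$--valued random vectors such that the supports of the differences $Y_m-Y_m'$ together span $F$. There are $c>0$ and a syndetic set of $n$, with indices $m=m(n)\le m_0$, such that the following holds. If $Y_{m,v}$ are independent copies of $Y_m$, independent of $\F_n$, and $V$ is $\F_n$--measurable, then
\[
X=V+\sum_{|v|=n}L(v)Y_{m,v}\qquad\text{satisfies}\qquad\P(|X-X'|>e^{nx})\ge c .
\]
\end{prop}

\begin{proof}
No nonzero operator on $F$ annihilates all the differences $Y_m-Y'_m$ a.s. By compactness there is $c>0$ such that
\begin{equation}\label{nondeg}
\max_{m\le m_0}\P\big(|a(Y_m-Y_m')|>c\|a\|_F\big)\ge c\qquad\text{for every operator }a\ne0\text{ on }F .
\end{equation}
Take $n$ from Lemma \ref{count}. By the pigeonhole principle there are an index $m$ and an event in $\F_n$ of probability at least $c$ with the following property. On this event at least $ce^{nh}$ vertices have $\|L(v)\|_F\ge ce^{ny}$ and satisfy the inequality in \eqref{nondeg} with $a=L(v)$ and this $m$. There \eqref{KRv} gives
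\[
\sup_z\P(|X-z|\le e^{nx}\mid\F_n)\le C\max\{e^{nx},e^{ny}\}\,e^{-n(y+h/2)},
\]
which is at most $1/2$ for large $n$. Now take $z=X'$.
\end{proof}

\subsection{Almost sure lower bounds}

\begin{lem}\label{boost}
Let $x\in\R$. Suppose that for every $\eps>0$ the set of $m$ with
\begin{equation}\label{hyp}
\P\big(|W_m-W_m'|>e^{(x-\eps)m}\big)\ge e^{-\eps m}
\end{equation}
is syndetic. Then $\liminf_n\frac1n\log|W_n|\ge x$ a.s.\ on survival.
\end{lem}

\begin{proof}
Keep only the edges whose matrix belongs to $G$. By \eqref{G} this gives a supercritical Galton--Watson process of finite variance, whose $k$--th generation has size of order $\mu(G)^k$ with positive probability. On survival the generations of the original tree tend to infinity, so a.s.\ some vertex is the root of such a subtree. Put $C_2=2C_1$ and $c_1=\frac12\log\mu(G)$. We conclude that, a.s.\ on survival, the event
\[
\mathcal E_k=\big\{\#\{u:|u|=k,\ \|L(u)^{-1}\|\le C_2^k\}\ge e^{c_1k}\big\}\in\F_k
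\]
occurs for all large $k$.

Let $\eps$ be small and $\theta=2\eps/c_1$. Every large $n$ can be written as $n=k+m$, where $m$ satisfies \eqref{hyp} and $\theta n\le k\le\theta n+C$. Apply \eqref{KRv}, given $\F_k$, to $W_n=\sum_{|u|=k}L(u)[W_m]_u$. We obtain
\[
\P\big(\mathcal E_k\cap\{|W_n|\le C_2^{-k}e^{(x-\eps)m}\}\big)\le C\big(e^{c_1k}e^{-\eps m}\big)^{-1/2}\le Ce^{-\eps n/2}.
\]
By the Borel--Cantelli lemma, the lower limit is at least $(1-\theta)(x-\eps)-\theta\log C_2$ a.s.\ on survival. Let $\eps\to0$.
\end{proof}

\section{Proof of the main Theorem}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $\ga=\ga(F)$ and $H=H(F)$. Let $b_n$ be the orthogonal projection of $M^nb$ on $H^\perp$, and put
\[
\xi_n=Z_1b_n-b_{n+1}=Db_n+(Mb_n-b_{n+1}).
\]
The vectors $\xi_n$ and $B-b_0$ take values in $F$, and their means lie in $H$. Since $W_k(\xi_m)=Z_{k+1}b_m-Z_kb_{m+1}$, a telescoping sum gives
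\begin{equation}\label{tele}
W_n=b_n+W_n(B-b_0)+\sum_{k=0}^{n-1}W_k(\xi_{n-1-k}).
\end{equation}
In particular $W_n-M^nb\in F$. If $F=0$ the theorem follows, so assume $F\ne0$.

\emph{Step 1: the upper bound.} Let $x>\max\{\ga,\rho\}$. Apply Lemma \ref{flag}(b) at a level $x_0\in(\ga,x)$ with $H_{x_0}(F)=H$. Then \eqref{adm} holds at level $x$ as well. Since $\|\xi_n\|_2\le Ce^{nx}$, Lemma \ref{mom} and \eqref{tele} give $\|W_n\|_{s_1}\le Cn^Ce^{nx}$. Markov's inequality and the Borel--Cantelli lemma yield $\limsup_n\frac1n\log|W_n|\le x$ a.s.

\emph{Step 2: the lower bound $\ga$.} Let $U_m\subseteq F$ be the span of the support of $W_m-W_m'$. Then $W_m-M^mb\in U_m$ a.s. We claim that $\sum_mU_m=F$. This sum contains $B-b$, and it contains
\begin{equation}\label{cond}
DM^mb=\E(W_{m+1}-M^{m+1}b\mid\F_1).
\end{equation}
It is also invariant. Indeed, if $u\perp U_{m+1}$, then $\sum_i\langle A_i^*u,[W_m]_i\rangle$ is a.s.\ constant. Given $\F_1$ the terms are independent, so each of them is constant. Hence $A_iU_m\subseteq U_{m+1}$ a.s., and the claim follows from the definition of $F$.

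We can therefore apply Proposition \ref{spread} to finitely many of the vectors $Y_m=W_m-M^mb$, with $V=Z_nM^mb$, so that $X=W_{n+m}$. This verifies the hypothesis of Lemma \ref{boost} for every $x<\ga$.

\emph{Step 3: the lower bound $\rho$.} We may assume $\rho>\ga$. In this step all vectors and matrices are taken on $\R^d/H$, which can only decrease $|W_n|$. Then $\frac1n\log|M^nb|\to\rho$, and \eqref{tele} holds with $b_n=M^nb$ and $\xi_n=DM^nb$. If $F=H$, then $W_n=M^nb$ and we are done, so let $F\ne H$.

The seminorms $\E|Dz|$ and $\|Dz\|_2$ have the same kernel, so they are equivalent. By the Cayley--Hamilton theorem, the kernel of the seminorm $\max_{0\le j<d}\E|DM^jz|$ is preserved by $M$. Therefore the limit
\[
\rho'=\lim_{n\to\infty}\frac1n\log\max_{0\le j<d}\E|DM^{n+j}b|\le\rho
\]
exists. Fix $x_0\in(\ga,\rho)$ with $H_{x_0}(F)=H$. Lemma \ref{flag}(b) gives a composition series of $F/H$ whose exponents all exceed $1$. Let $s$ be the smallest of them. Lemma \ref{mom}, applied on $\R^d/H$, and \eqref{tele} show that
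\begin{equation}\label{fluct}
\|W_n-M^nb\|_s\le C_x\,n\,e^{nx}\qquad\text{for every }x>\max\{x_0,\rho'\}.
\end{equation}
If $\rho'<\rho$, we take $x<\rho$ in \eqref{fluct}. Then $W_n-M^nb=o(|M^nb|)$ a.s., as required.

Suppose that $\rho'=\rho$, and let $\eps>0$. By Jensen's inequality and \eqref{cond},
\[
\E|W_m-W_m'|\ge\E|W_m-M^mb|\ge\E|DM^{m-1}b|\ge2e^{(\rho-\eps)m}
\]
for a syndetic set of $m$. By \eqref{fluct}, $\|W_m-W_m'\|_s\le e^{(\rho+\eps)m}$ for large $m$. So \eqref{PZ} gives
\[
\P\big(|W_m-W_m'|>e^{(\rho-\eps)m}\big)\ge e^{-2\eps ms/(s-1)}
\]
on a syndetic set. Since $s$ does not depend on $\eps$, Lemma \ref{boost} applies with $x=\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm2} to constant vectors $B=b$ running through a basis. The limit $\la$ of $\frac1n\log\|Z_n\|$ is the largest of the resulting exponents. If $Z_1$ is not constant, we can choose the basis so that $\P(Db\ne0)>0$ for each of its vectors. In the irreducible case we then always have $F=\R^d$ and $\ga(F)=\ga:=\inf_{0<s\le2}\La(s)/s$.

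If $H(F)=\R^d$, then $\la=\ga$ and $\inf_{1<s\le2}\La(s)/s>\ga$. Hence also $\la_*=\ga$. If $H(F)=0$, then $\inf_{1<s\le2}\La(s)/s=\ga$, and
\[
\la=\max\{\ga,\log r(M)\}=\inf_{1<s\le2}\Psi(s).
\]
For $s\le1$ the bound $\E\|Z_n\|^s\le m_{n,\R^d}(s)$ gives $\la\le\Psi(s)$. So $\la=\la_*$ again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $R$ be any solution, and let $V$ be the affine hull of its support. Given the coefficients, the support of $B+\sum_iA_iR_i$ has affine hull $B+\sum_iA_iV$. This must lie in $V$ a.s., so $V=\R^d$ by assumption. Iteration of \eqref{eq} gives
\begin{equation}\label{iter}
R\stackrel{\mathcal D}{=}\sum_{k<n}W_k+\sum_{|v|=n}L(v)R_v,
\end{equation}
with independent copies $R_v$ of $R$, independent of $\F_n$. If $0<x<\ga$, Proposition \ref{spread} yields $\P(|R-R'|>e^{nx})\ge c$ for arbitrarily large $n$. This is impossible, and (i) follows.

Part (ii) is contained in Proposition \ref{constr}. Together with Markov's inequality, that proposition also gives the upper bound in (iii).

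For the lower bound, let $E$ attain the minimum defining $\chi$. Choose $s'<\chi$ with $\La_E(s')<0$, and let $s\in(\chi,p)$. By convexity $\La_E(s)>0$. By Lemma \ref{dual} there is an attainable pair, with some block length $n$, such that $sy+h>0$. The same lemma gives $s'y+h<0$. Hence $y>0$ and $-sy<h<0$. By Lemma \ref{weights},
\[
\P\big(\|L(v)\|\ge e^{kny}\text{ for some }|v|=kn\big)\ge\frac{(\E\Omega_k)^2}{\E\Omega_k^2}\ge ce^{knh}\ge ce^{-skny}.
\]
Inequality \eqref{nondeg} for $Y_0=R$ implies $\inf_z\P(|aR-z|>c\|a\|)\ge c$ for all $a\ne0$, with a smaller $c$. On the event above choose one such vertex $v$, and in \eqref{iter} condition on everything except $R_v$. We obtain $\P(|R|>ce^{kny})\ge ce^{-skny}$ for all $k$. By monotonicity of the tail, the lower limit in (iii) is at least $-s$. Now let $s\downarrow\chi$.
\end{proof}

\section{Products of large sparse matrices}

Throughout this section the hypotheses of Theorem \ref{thm3} are in force, and constants do not depend on $K$. We write $|X|_s=(K^{-1}\sum_i|X_i|^s)^{1/s}$ for $X\in(\R^d)^K$, and $\ga=\inf_{0<s\le2}\La(s)/s$.

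Tracing \eqref{sparse} backwards for $\tau$ steps from site $1$ gives an $N$--ary tree of height $\tau$ whose vertices are labelled by sites. Let $\mathcal G_\tau$ be the event that the labels are distinct within each generation. We can couple this tree with one having independent uniform labels and independent matrices so that the two agree on $\mathcal G_\tau$. A union bound gives
\begin{equation}\label{coll}
\P(\mathcal G_\tau^c)\le N^{2\tau}/K .
\end{equation}

\begin{lem}\label{upper}
Let $s\in(0,2]$ and $x>\Psi(s)$. For all large $K$, all $t$ and all deterministic $X(0)$,
\[
\E|X(t)|_s^s\le Ce^{sxt}|X(0)|_s^s .
\]
Consequently $\limsup_K\la_K\le\la_*$.
\end{lem}

\begin{proof}
Along each backward path the matrices are independent copies of $A$, and the final label is uniform and independent of them. For $s\le1$ the assertion thus follows by subadditivity.

Let $s>1$ and $\Psi(s)<x'<x$. The identity $Z_\tau z=M^\tau z+\sum_{k<\tau}W_k(DM^{\tau-1-k}z)$ and Lemma \ref{mom} give $\|Z_\tau z\|_s\le Ce^{x'\tau}|z|$. Combining this with \eqref{basic} for the centered part, we get
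\[
\Big\|\sum_{|v|=\tau}L(v)Y_v\Big\|_s\le Ce^{x'\tau}\|Y\|_s
\]
for independent copies $Y_v$ of any $Y$, independent of $\F_\tau$. We use this on $\mathcal G_\tau$, with $Y$ sampled uniformly from the coordinates of $X(t)$.

On $\mathcal G_\tau^c$ we bound $|X_1(t+\tau)|^s$ by $N^{\tau(s-1)}$ times the sum of the $s$--th powers of the contributions of single paths. This event is independent of the matrices, and by symmetry each final label is still uniform given it. Hence
\[
\E\big(|X(t+\tau)|_s^s\mid X(t)\big)\le\big(Ce^{sx'\tau}+C_\tau/K\big)|X(t)|_s^s .
\]
For $\tau$ large and then $K$ large, the factor is at most $e^{sx\tau}$. We iterate, and bound each of the remaining steps, fewer than $\tau$ in number, by the factor $N^s\E\|A\|^s$.
\end{proof}

From now on $X_1(0)=\ldots=X_K(0)=z$, where $|z|=1$, and $a_t=\E\log|X_1(t)|$. Consider a backward path from site $i$ at time $t+k$ to site $i'$ at time $t$, selected using only $X(t)$ and the indices $\sigma_j(\cdot,\cdot)$. Each forward step along it has the form $Y\mapsto AY+V$, with $A$ independent of $(Y,V)$. By \eqref{ND}, $\log^-(|AY+V|/|Y|)$ has a bounded conditional second moment. Therefore
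\begin{equation}\label{path}
\big\|\log^-\big(|X_i(t+k)|/|X_{i'}(t)|\big)\big\|_2\le Ck .
\end{equation}
In particular all $X_i(t)$ are a.s.\ nonzero, $\|\log^-|X_i(t)|\|_2\le Ct$, and $a_t$ is finite.

Let $\Pi_1,\ldots,\Pi_K$ be the blocks in the first block row of the product of $\tau$ steps of \eqref{sparse}. Put $\Gamma_\tau=(\sum_i\|\Pi_i\|^2)^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\Gamma_\tau\ge\min\{K,N^\tau\}^{-1/2}|X_1(\tau)| .
\end{equation}

\begin{lem}\label{super}
For all $K$ and $\tau$ we have $\la_K\ge(\E\log\Gamma_\tau-C)/(\tau+1)$.
\end{lem}

\begin{proof}
We first show that if $Y_i$ are independent and $\Q(Y_i,\eps c_i)\le C\eps^\delta$ for all $\eps>0$, where $c_i>0$, then
\begin{equation}\label{logsum}
\E\log\Big|\sum_iY_i-y\Big|\ge\frac12\log\sum_ic_i^2-C\qquad\text{for every }y\in\R .
\end{equation}
Normalize $\sum c_i^2=1$ and let $r\in(0,1)$. If some $c_i\ge\sqrt r$, then $\Q(\sum_j Y_j,r)\le\Q(Y_i,r)\le Cr^{\delta/2}$. Otherwise apply Theorem \ref{KR} with $r_i=\eps_0c_i$, where $\eps_0\le1$ is fixed so that $\Q(Y_i,r_i)\le1/2$. It gives $\Q(\sum_j Y_j,r)\le\Q(\sum_j Y_j,\sqrt r)\le C\sqrt r$. Integration in $r$ proves \eqref{logsum}.

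Now write $X_1(t+1+\tau)=\sum_i\Pi_iX_i(t+1)$, where the blocks $\Pi_i$ are independent of the first $t+1$ steps. Choose a coordinate vector $e$, depending on these blocks, such that $u_i=\Pi_i^*e$ satisfy $\sum|u_i|^2\ge\Gamma_\tau^2/d$. Put $z_i=X_{\sigma_1(i,t)}(t)$, and condition on everything except the matrices $A_1(i,t)$, $i\le K$. Then $\langle e,X_1(t+1+\tau)\rangle$ is a constant plus $\sum_i\langle u_i,A_1(i,t)z_i\rangle$. By \eqref{ND} and \eqref{logsum}, the conditional expectation of $\log|X_1(t+1+\tau)|$ is at least
\[
\frac12\log\sum_i|u_i|^2|z_i|^2-C\ \ge\ \log\Gamma_\tau+\sum_i\frac{|u_i|^2}{\sum_j|u_j|^2}\log|z_i|-C,
\]
where we used the concavity of the logarithm. The $u_i$ are independent of the $z_i$, and $\E\log|z_i|=a_t$ by symmetry. Thus $a_{t+\tau+1}\ge a_t+\E\log\Gamma_\tau-C$. Since $\la_K\ge\limsup_ta_t/t$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
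In view of Lemma \ref{upper}, only the lower bound remains.

\emph{Step 1: $\liminf_K\la_K\ge\ga$.} Let $\Theta_\tau=\sum_{|v|=\tau}\|L(v)\|^2$. In the coupling above, $\Gamma_\tau^2=\Theta_\tau$ on $\mathcal G_\tau$. For fixed $\tau$, \eqref{path} and \eqref{CS} bound $\log^-\Gamma_\tau$ in $L^2$ uniformly in $K$. Hence, by \eqref{coll},
\[
\liminf_{K\to\infty}\E\log\Gamma_\tau\ge\tfrac12\E\log\Theta_\tau .
\]
Apply Theorem \ref{thm2} with an independent standard Gaussian vector $B$. It gives $\frac1\tau\log|W_\tau|\to\ga$ a.s. Since $\E(|W_\tau|^2\mid\F_\tau)\le d\,\Theta_\tau$, we get $\P(\Theta_\tau\ge e^{2(\ga-\eps)\tau})\to1$ for every $\eps>0$. Also $\|\log^-\Theta_\tau\|_2\le C\tau$, by \eqref{ND} along one branch. So $\liminf_\tau\frac1{2\tau}\E\log\Theta_\tau\ge\ga$, and Lemma \ref{super} completes this step.

\emph{Step 2: the case $\la_*>\ga$.} Choose $s\in(0,2]$ with $\La(s)/s<\la_*$. By \eqref{lastar}, $s>1$ and
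\[
\varrho:=\log r(M)=\Psi(s)\ge\la_* .
\]
Choose the initial unit vector $z$ with $\frac1t\log|M^tz|\to\varrho$. Fix a large $\beta$, put $\tau=\lceil\beta\log K\rceil$, and let $\eps>0$ be small in terms of $\beta$ and $s$.

Let $\overline X(t)=K^{-1}\sum_iX_i(t)$. Given $X(t)$, the vectors $X_i(t+1)$ are i.i.d.\ with mean $M\overline X(t)$. The von Bahr--Esseen inequality and Lemma \ref{upper} give
\[
\|\overline X(t+1)-M\overline X(t)\|_s\le CK^{1/s-1}e^{(\varrho+\eps)t}.
\]
Multiplying by $M^{\tau-1-t}$ and summing over $t<\tau$, we obtain
\[
\|\overline X(\tau)-M^\tau z\|_s\le C\tau K^{1/s-1}e^{(\varrho+\eps)\tau}=o\big(e^{(\varrho-\eps)\tau}\big).
\]
So, with probability tending to one, $|\overline X(\tau)|\ge e^{(\varrho-\eps)\tau}$ and, by Lemma \ref{upper}, $|X(\tau)|_s\le e^{(\varrho+2\eps)\tau}$. On this event we apply \eqref{PZ} to a uniformly chosen site. The proportion of sites with
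\begin{equation}\label{large}
|X_i(\tau)|\ge\tfrac12e^{(\varrho-\eps)\tau}
\end{equation}
is at least $(e^{-3\eps\tau}/2)^{s/(s-1)}\ge K^{-1/8}$.

Let $k=\lfloor\log K/(4\log N)\rfloor$, and consider the ancestors at time $\tau$ of site $1$ at time $\tau+k$. They are independent of $X(\tau)$. By \eqref{coll}, outside an event of probability $K^{-1/2}$ they coincide with $N^k\ge K^{1/4}/N$ independent uniform sites. So the ancestor $i^*$ with the largest $|X_{i^*}(\tau)|$ satisfies \eqref{large} with probability tending to one. Comparison with the first ancestor gives $\|\log^-|X_{i^*}(\tau)|\|_2\le C\tau$. Using \eqref{path} along a path to $i^*$, we conclude that
\[
a_{\tau+k}\ge(\varrho-\eps)\tau-o(\tau)-Ck .
\]
By Lemma \ref{super} and \eqref{CS},
\[
\liminf_{K\to\infty}\la_K\ge\liminf_{K\to\infty}\frac{a_{\tau+k}-\frac12\log K-C}{\tau+k+1}\ge\varrho-\eps-\frac C\beta,
\]
where $C$ does not depend on $\beta$ or $\eps$. Letting $\eps\to0$ and then $\beta\to\infty$ completes the proof.
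\end{proof}

\end{document}
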